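\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lrcorner$}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\Top}{\mathrm{top}}
\newcommand{\Sg}{\mathrm{Sg}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\sd}{\leq_{\mathrm{sd}}}

\title{Fully polynomial-time parameterized algorithms\\ for all tractable constraint satisfaction problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fomin, Lokshtanov, Pilipczuk, Saurabh and Wrochna asked which polynomial-time problems can be solved in time polynomial in the treewidth $k$ and nearly linear in the input size $n$. One of their main results is an $\Oh(k^3\cdot n)$ bound for systems of linear equations. We answer the question for all constraint satisfaction problems over a fixed finite language $\Gamma$.

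We prove the following:
\begin{enumerate}[--]
\item for every $\Gamma$ on the tractable side of the CSP dichotomy, a solution can be found deterministically in time $\Oh(k^3\cdot n)$, given a tree decomposition of width $k$ of the incidence graph;
\item if no decomposition is given, time $\Oh(k^7\cdot n\log n)$ suffices;
\item arbitrary instances can be solved in time $\Oh(n^4)$, and planar ones in time $\Oh(n^{5/2})$.
\end{enumerate}
The exponents do not depend on $\Gamma$. For all remaining languages the problem is NP-complete, so the classification is complete unless $\mathrm{P}=\mathrm{NP}$.

The algorithm combines local consistency with a relaxation over one fixed Mal'tsev algebra, and it only ever compares neighbouring bags. Its analysis does not use the tractability theorem of Bulatov and Zhuk, and so gives another proof of that theorem.
\end{abstract}

\section{Introduction}\label{sec:intro}

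Dynamic programming over a tree decomposition of width $k$ solves a great many problems in time $2^{\Oh(k)}\cdot n$. For a problem that is already in P, this is useful only while $k$ is at most logarithmic in $n$. Fomin et al.~\cite{FLPSW} therefore proposed to look for {\em fully polynomial FPT} algorithms, with running time $k^{\Oh(1)}\cdot n$ or $k^{\Oh(1)}\cdot n\log n$. They found such algorithms for Gaussian elimination, maximum matching and maximum vertex flow. Not every problem in P has one: under the Strong Exponential Time Hypothesis (SETH), the diameter of a graph cannot be computed in time $2^{o(k)}\cdot n^{2-\varepsilon}$~\cite{AVW}.

This raises the question of where the boundary lies. Constraint satisfaction is a natural class in which to look for a complete answer. A {\em language} $\Gamma$ is a finite set of relations on a finite set $D$. An instance of $\CSP(\Gamma)$ is a set of variables and a list of constraints, each of which applies a relation of $\Gamma$ to a tuple of variables. The task is to assign values in $D$ to the variables so that all constraints hold. Examples include 2-SAT, Horn 3-SAT, graph homomorphism problems, and equations of bounded length over a finite field.

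Bulatov~\cite{Bul17} and Zhuk~\cite{Zhuk20} proved that $\CSP(\Gamma)$ is in P whenever $\Gamma$ satisfies an algebraic condition; we call such languages {\em Taylor}. For all other languages the problem is NP-complete~\cite{BJK,BK12}. The algorithms for Taylor languages interleave propagation with linear algebra, and they make many passes over the whole instance. It is not clear from them that a small separator should help at all.

\paragraph*{Our contribution.}
The {\em incidence graph} of an instance joins every constraint to the variables it mentions. It is the counterpart of the row--column graph of a matrix. We write $n$ for its number of vertices.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a Taylor language. There is a deterministic algorithm that takes an instance of $\CSP(\Gamma)$ and a tree decomposition of its incidence graph of width at most $k$, runs in time $\Oh(k^3\cdot n)$, and either finds a solution or correctly reports that there is none.
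\end{theorem}

Thus the bound obtained in~\cite{FLPSW} for linear equations holds for every tractable language. The language affects only the hidden constant, which is very large. Together with the known hardness result, this gives a dichotomy.

\begin{corollary}\label{cor:dich}
Assume $\mathrm{P}\neq\mathrm{NP}$. For every language $\Gamma$, the problem $\CSP(\Gamma)$ is in $\mathrm{P}$ if and only if it can be solved in time $\Oh(k^3\cdot n)$ when a tree decomposition of width $k$ is given.
\end{corollary}

The theorem also has consequences for instances that come without a decomposition.

\begin{corollary}\label{cor:nodec}
Let $\Gamma$ be a Taylor language. An instance of $\CSP(\Gamma)$ can be solved
\begin{enumerate}[(a)]
\item in time $\Oh(k^7\cdot n\log n)$, if its incidence graph has treewidth at most $k$;
\item in time $\Oh(n^{5/2})$, if its incidence graph is planar;
\item in time $\Oh(v^3\cdot n)\leq\Oh(n^4)$, where $v$ is the number of variables.
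\end{enumerate}
\end{corollary}

Let us explain the main difficulty. Known algorithms repeatedly determine, for every variable and every value, whether that choice can be extended in some subinstance or relaxation. This task is too expensive for us, even for Horn formulas. Take two sets $A,B\subseteq\{0,1\}^\delta$. Introduce variables $x_a$ for $a\in A$ and $y_1,\ldots,y_\delta$. Write a clause $x_a\to y_j$ whenever $a_j=0$, and a clause $\neg\bigwedge_{j\colon b_j=1}y_j$ for each $b\in B$, split into Horn clauses of length at most three. The incidence graph has treewidth at most $\delta+1$, and $x_a=1$ extends to a solution exactly when no vector of $B$ is orthogonal to $a$. So under SETH the extendable values cannot be listed in time $k^{\Oh(1)}\cdot n^{2-\varepsilon}$~\cite{Wil05}; see~\cite{JK14} for a related bound.

Our algorithm therefore keeps values that may belong to no solution. It enforces local consistency inside the bags. It also requires each surviving tuple to extend to a solution of a relaxation over a free Mal'tsev algebra. Relations over this algebra have small generating sets and can shrink only $\Oh(k)$ times, so the whole computation is message passing with $\Oh(k)$ rounds per bag. The core of the paper is Theorem~\ref{thm:ext}. It identifies a nonempty set of {\em top} values in every domain, and shows that every surviving tuple of top values extends to a true solution. The proof retracts a counterexample as far as possible and finds that what remains has a Mal'tsev polymorphism. On such an instance the relaxation is exact.

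\paragraph*{Related work on fully polynomial algorithms.}
After~\cite{FLPSW}, algorithms of this kind were found for further problems, among them weighted matching~\cite{IOO} and high-accuracy linear programming~\cite{DLY}. For matrices, fast matrix multiplication lowers the cost of factorization to $\Oh(k^{\omega-1}\cdot n)$~\cite{Sol}. Work on constraint satisfaction parameterized by treewidth has concentrated on algorithms exponential in $k$, from~\cite{Fre90} to the tight bounds of~\cite{GMOPRZ}. We know of no earlier bound for all Taylor languages that is polynomial in $k$ and subquadratic in $n$.

\paragraph*{Related work on algorithms for Taylor languages.}
The exponents of the algorithms in~\cite{Bul17,Zhuk20} depend on the domain size. Very recently, Zhuk~\cite{Zhuk26} gave a new proof of the dichotomy, by showing that singleton tests with arc consistency and level $\lfloor|D|/2\rfloor$ of the affine hierarchy solve all Taylor languages. He also reports other recent announcements, including one of a simple algorithm, which we have not seen. Building on his work, Bodirsky~\cite{Bod26} obtained exponents independent of the language: $\widetilde{\Oh}(N^6)$ for decision and $\widetilde{\Oh}(N^7)$ for search, where $N$ is the input length. Corollary~\ref{cor:nodec}(c) lowers both exponents to $4$ for a fixed language, although his dependence on $|D|$ is far better than ours. For Mal'tsev languages, Lagerkvist~\cite{Lag26} recently reduced the running time of the Bulatov--Dalmau algorithm~\cite{BD06} to $\Oh(v^2\cdot n)$. We use his procedure as a subroutine.

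\paragraph*{Related work on the algebraic tools.}
The chains of subalgebras that define top values are a variant of Zhuk's strong subalgebras~\cite{Zhuk20,Zhuk24} and of Brady's stable subalgebras~\cite{Brady}. Lemmas~\ref{lem:center}--\ref{lem:image} have close relatives in those works; we prove the versions we need. The proof of Lemma~\ref{lem:poly} uses the blockers and crosses of~\cite{MMM,KS17}. The analysis of a minimal retract is modelled on tame congruence theory~\cite{HM}, in particular on the Twin Lemma of Kiss~\cite{Kiss}. We pass to a tree-partition by splitting vertices, as in~\cite{FLPSW}.

\paragraph*{Outline.}
Section~\ref{sec:prelims} states the known results that we use. Section~\ref{sec:top} develops top elements. Section~\ref{sec:strat} defines the consistency condition and proves that it is sufficient. Section~\ref{sec:algo} shows how to enforce it in time $\Oh(k^3\cdot n)$. Section~\ref{sec:concl} lists open problems.

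\section{Preliminaries}\label{sec:prelims}

\paragraph*{Notation.}
We work on a word RAM, and constants in the $\Oh$-notation may depend on $\Gamma$. We assume that $1\leq k\leq n$ and that the given decomposition has $\Oh(n)$ nodes. Operations are applied to tuples coordinatewise. We write $\pr_W$ for the projection to a set $W$ of coordinates.

\paragraph*{Languages.}
An operation $h$ is {\em idempotent} if $h(u,\ldots,u)=u$, and {\em cyclic} if its value is unchanged by a cyclic shift of the arguments. A {\em polymorphism} of $\Gamma$ is an operation on $D$ that preserves all relations of $\Gamma$. We call $\Gamma$ {\em Taylor} if it has a cyclic polymorphism of some odd arity $p\geq 3$. By~\cite{BK12} this agrees with the usual definitions, and by~\cite{BJK,BK12} the problem $\CSP(\Gamma)$ is NP-complete for all other languages.

We may assume that the cyclic polymorphism $c$ is idempotent. Indeed, replacing $\Gamma$ by its core changes neither satisfiability nor the incidence graph. On the core, $u\mapsto c(u,\ldots,u)$ is an automorphism, and we compose $c$ with its inverse. The arity $p$ is fixed from now on.

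\paragraph*{Algebras and absorption.}
We use standard terminology from universal algebra; see~\cite{Brady}. We identify subuniverses with subalgebras, and take both to be nonempty. We write $X\sd\prod_jA_j$ if $X$ is a subalgebra of the product that projects onto every factor. A subdirect binary relation is {\em linked} if it is connected as a bipartite graph. A subalgebra $C$ of $B$ is {\em $3$-absorbing} if some ternary term takes a value in $C$ whenever at least two of its arguments are in $C$ and the third is in $B$. We need two refinements of the Absorption Theorem of Barto and Kozik~\cite{BK12}, which originate in~\cite{Zhuk20}.

\begin{theorem}[{\cite[Section~4.1]{BBBKZ}}]\label{thm:abs}
Let $B$ and $Q$ be finite idempotent algebras with a common cyclic term. Suppose that $Q$ has no proper $3$-absorbing subalgebra.
\begin{enumerate}[(a)]
\item If $Y\sd Q\times Q$ is linked, then $Y=Q\times Q$.
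\item If $X\sd B\times Q$, then $\{b\in B\colon \{b\}\times Q\subseteq X\}$ is empty or a $3$-absorbing subalgebra of $B$.
\end{enumerate}
\end{theorem}

Given a $p$-ary operation $c$, define
\[ f(u,v,w)=c(u,\ldots,u,v,\ldots,v,w), \]
where each of $u$ and $v$ is repeated $(p-1)/2$ times. We call a finite algebra $(A;c)$ {\em lean} if $c$ is idempotent and cyclic, and $f$ witnesses every $3$-absorption in every member of the variety generated by $(A;c)$. The next lemma comes from the theory of minimal Taylor algebras~\cite{BBBKZ}. We include the short proof.

\begin{lemma}\label{lem:lean}
Every finite algebra with an idempotent cyclic $p$-ary basic operation has a $p$-ary term operation $c$ with which its universe forms a lean algebra.
\end{lemma}
\begin{proof}
Among the cyclic $p$-ary term operations, choose $c$ so that it generates an inclusion-minimal clone. Let $B$ be in the variety generated by $(A;c)$, and let $C$ be $3$-absorbing in $B$ with respect to a term $t$. The Boolean majority of $p$ bits is a composition of ternary majorities. The same composition of copies of $t$ is a term $M$ whose value is in $C$ whenever more than half of its arguments are. Let $c'$ be $c$ applied to the $p$ cyclic shifts of $M$. Then $c'$ is cyclic and has the same majority property, so it preserves $E=(C\times B)\cup(B\times C)$. By minimality $c$ is a term in $c'$, so $c$ preserves $E$ as well.

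Suppose that $b\in B^p$ has $(p+1)/2$ cyclically consecutive entries in $C$. Pairing $b$ with a suitable shift of itself gives $p$ pairs in $E$. Hence $(c(b),c(b))\in E$, that is, $c(b)\in C$. Any two arguments of $f$ occupy at least $(p+1)/2$ cyclically consecutive positions, so $f$ witnesses the absorption.
\end{proof}

\paragraph*{Cube and parallelogram terms.}
A {\em $3$-cube term} is a $7$-ary term that, for all $\alpha,\beta$, maps the seven triples of $\{\alpha,\beta\}^3\setminus\{(\alpha,\alpha,\alpha)\}$, taken in a fixed order, to $(\alpha,\alpha,\alpha)$.

\begin{theorem}[\cite{BIMMVW,KS12}; see {\cite[Theorem~2.1]{BMS}}]\label{thm:cube}
A variety with a $3$-cube term has a term $\pi$ that satisfies
\begin{equation}\label{eq:par}
\pi(u,u,v,w,v,v)=\pi(v,u,u,v,w,v)=\pi(v,u,u,v,v,w)=v.
\end{equation}
\end{theorem}

\paragraph*{Mal'tsev algebras.}
A {\em Mal'tsev algebra} has one ternary operation $\mu$, with $\mu(u,v,v)=\mu(v,v,u)=u$. Fix a finite Mal'tsev algebra $F$. The {\em signature} of $M\subseteq F^\ell$ is the set of triples $(i,a,b)$ for which two tuples of $M$ agree before position $i$ and have entries $a$ and $b$ at position $i$. A {\em representation} of $M$ lists one such pair of tuples for each triple in the signature. It has size $\Oh(\ell^2)$.

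\begin{theorem}\label{thm:rep}
Let $M$ be a subalgebra of $F^\ell$.
\begin{enumerate}[(a)]
\item {\rm\cite{BD06}} Any representation of $M$ generates $M$. Hence a proper subalgebra of $M$ has a strictly smaller signature, and chains of subalgebras of $F^\ell$ have length $\Oh(\ell)$.
\item {\rm\cite{Lag26}} Given a representation of $M$, two coordinates $i,j$ and a subalgebra $C$ of $F^2$, a representation of $\{\varphi\in M\colon(\varphi_i,\varphi_j)\in C\}$ can be computed in time $\Oh(\ell^2)$.
\item {\rm\cite{Fle}} For any $i,j$ there are homomorphisms $h,h'$ from $\pr_iM$ and $\pr_jM$ onto a common algebra such that $\pr_{i,j}M=\{(a,b)\colon h(a)=h'(b)\}$.
\end{enumerate}
\end{theorem}

\section{Top elements}\label{sec:top}

In this section we fix a lean algebra. All algebras are finite members of its variety, and ``$C$ absorbs $B$'' means that $C$ is a subalgebra of $B$ which is $3$-absorbing, and hence absorbing with respect to $f$. Absorption is preserved by images and preimages under surjective homomorphisms. If $C$ absorbs $B$ and meets a subalgebra $B'$, then $C\cap B'$ absorbs $B'$.

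\subsection{Reachable subalgebras}

We call an algebra {\em basic} if it has at least two elements, is simple, and has no proper absorbing subalgebra.

\begin{lemma}\label{lem:center}
Let $Q$ be basic, and suppose that $X\sd B\times Q$ is not the graph of a map from $B$ to $Q$. Let $Z=\{b\in B\colon\{b\}\times Q\subseteq X\}$.
\begin{enumerate}[(a)]
\item $Z$ is nonempty and absorbs $B$.
\item If a subalgebra $C$ of $B$ meets $Z$, then so does every absorbing subalgebra of $C$.
\end{enumerate}
In particular, a subdirect product of two basic algebras is either the full product or the graph of a bijection.
\end{lemma}
\begin{proof}
We show by induction on $j\geq2$ that any $j$ elements of $Q$ have a common neighbour in $X$. Fix $q_3,\ldots,q_j$, and let $Y$ be the set of pairs $(q,q')$ such that $q,q',q_3,\ldots,q_j$ have a common neighbour. By idempotence, $Y$ is a subalgebra of $Q\times Q$. If $j=2$, then $Y$ is reflexive, symmetric and larger than the diagonal. Its transitive closure is a congruence, hence equal to $Q\times Q$, so $Y$ is linked. If $j\geq 3$, then $Y$ contains $\{q_3\}\times Q$ and $Q\times\{q_3\}$ by induction, so again it is subdirect and linked. Theorem~\ref{thm:abs}(a) gives $Y=Q\times Q$. Thus $Z\neq\emptyset$, and Theorem~\ref{thm:abs}(b) gives (a).

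For (b), let $N(b)$ be the set of neighbours of $b$, which is a subalgebra of $Q$. Let $C'$ absorb $C$, take $z\in C\cap Z$, and choose $b\in C'$ with $|N(b)|$ maximum. Then $f(z,b,b)\in C'$, and its neighbourhood contains $f(Q,N(b),N(b))\supseteq N(b)$. By maximality, $f(Q,N(b),N(b))=N(b)$. The same holds in the other two positions. So $N(b)$ absorbs $Q$, which gives $N(b)=Q$ and $b\in Z$.

The last statement follows from (a), exchanging the factors if necessary.
\end{proof}

\begin{definition}
A subalgebra $C$ of $B$ is a {\em step} of $B$ if either
\begin{itemize}
\item $C\neq B$ and $C$ absorbs $B$ (an {\em absorbing step}), or
\item $C$ is a fibre of a homomorphism from $B$ onto a basic algebra (a {\em quotient step}).
\end{itemize}
We call $C$ {\em reachable} in $B$ if there is a chain $B=B_0\supset\dots\supset B_\ell=C$, with $\ell\geq0$, in which each member is a step of the previous one. An element $a$ is {\em top} in $B$ if $\{a\}$ is reachable. The set of top elements is denoted $\Top(B)$.
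\end{definition}

If $|B|\geq2$ and $B$ has no absorbing step, then its quotient by a maximal proper congruence is basic, and every class of that congruence is a step. This has two consequences. Every reachable subalgebra of $B$ contains a top element of $B$. Moreover, if no reachable subalgebra of $B$ has an absorbing step, then $\Top(B)=B$. Note also that the preimage of a reachable subalgebra under a surjective homomorphism is reachable.

For example, in a semilattice only the absorbing element is top. In the two-element majority algebra and in an affine space, all elements are top.

\begin{lemma}\label{lem:meet}
Let $B$ and $C$ be reachable in $A$.
\begin{enumerate}[(a)]
\item If $h$ maps $B$ homomorphically onto a basic algebra $Q$, then $h(B\cap C)$ is $Q$ or has at most one element.
\item If $B\cap C\neq\emptyset$, then $B\cap C$ is reachable in $C$, and hence in $A$.
\end{enumerate}
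\end{lemma}
\begin{proof}
We prove (a) by induction on the total length of the chains leading to $B$ and $C$. The case $C=A$ is trivial. Otherwise let $C^+$ precede $C$ in its chain, and put $Y=B\cap C^+$. By induction we may assume $h(Y)=Q$. If $C$ absorbs $C^+$, then $h(B\cap C)$ is empty or absorbs $Q$, and we are done.

Suppose that $C$ is a fibre of a homomorphism $h'$ from $C^+$ onto a basic algebra $Q'$. Apply the induction hypothesis with $C^+,h',B$ in the roles of $B,h,C$. It shows that $h'(Y)$ is a single element or $Q'$. In the first case $B\cap C$ is empty or equal to $Y$. In the second, $(h,h')(Y)\sd Q\times Q'$, and Lemma~\ref{lem:center} shows that $h(B\cap C)$ is $Q$ or a single element.

For (b), intersect the chain leading to $B$ with $C$. Each step turns into a step or an equality. This is clear for absorbing steps, and follows from (a) for quotient steps.
\end{proof}

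\begin{lemma}\label{lem:image}
If $h\colon A\to B$ is a surjective homomorphism, then $h(\Top(A))\subseteq\Top(B)$.
\end{lemma}
\begin{proof}
We use induction on $|A|$, and may assume $|A|\geq2$. Let $a\in\Top(A')$ for a step $A'$ of $A$, and put $B'=h(A')$. By induction, $h(a)\in\Top(B')$. If $A'$ absorbs $A$, then $B'$ absorbs $B$ and we are done.

Otherwise $A'=g^{-1}(q)$ for a homomorphism $g$ from $A$ onto a basic algebra $Q$. Let $X=(h,g)(A)\sd B\times Q$, so that $B'=\{b\colon(b,q)\in X\}$. If $X$ is the graph of a map from $B$ to $Q$, then $B'$ is a quotient step of $B$ and we are done.

In the remaining case take $Z\subseteq B'$ as in Lemma~\ref{lem:center}. Every member of the chain from $B'$ to $\{h(a)\}$ meets $Z$. Indeed, suppose that a member $C$ does. An absorbing step of $C$ meets $Z$ by Lemma~\ref{lem:center}(b). A quotient step meets $Z$ because $Z\cap C$ absorbs $C$, and so maps onto every basic quotient of $C$. Hence $h(a)\in Z$. Both $Z$ and $\{h(a)\}$ are reachable in $B'$, so $\{h(a)\}$ is reachable in $Z$ by Lemma~\ref{lem:meet}(b). Finally, $Z$ is reachable in $B$.
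\end{proof}

A {\em box} in a product $\prod_jP_j$ is a set $\prod_jB_j$ in which each $B_j$ is reachable in $P_j$. A {\em top tuple} is an element of $\prod_j\Top(P_j)$.

\begin{corollary}\label{cor:box}
If $X\sd\prod_jP_j$ meets a box $\Lambda$, then $X\cap\Lambda$ is reachable in $X$ and contains a top tuple.
\end{corollary}
\begin{proof}
The set $X\cap\Lambda$ is an intersection of preimages of reachable subalgebras, so it is reachable by Lemma~\ref{lem:meet}(b). It contains a top element of $X$, whose entries are top by Lemma~\ref{lem:image}.
\end{proof}

\begin{lemma}\label{lem:dense}
If a subalgebra $P$ of $A$ contains $\Top(A)$, then $\Top(A)\subseteq\Top(P)$.
\end{lemma}
\begin{proof}
Intersect a chain leading to $a\in\Top(A)$ with $P$. An absorbing step turns into an absorbing step or an equality. A quotient step remains one, because each fibre of its homomorphism is reachable in $A$ and therefore meets $P$.
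\end{proof}

\subsection{Polynomials on top elements}

A {\em polynomial} $h$ of $X\sd\prod_{x\in U}P_x$ is a term in which some variables have been replaced by fixed tuples of $X$. It induces an operation $h_x$ on each $P_x$, and so acts on any product of copies of the algebras $P_x$. We now show that, once polynomials are allowed, the top elements carry an operation satisfying~\eqref{eq:par}.

\begin{lemma}\label{lem:poly}
Let $X\sd\prod_{x\in U}P_x$ and $T_x=\Top(P_x)$. Then $X$ has a unary polynomial $\rho$ and a $6$-ary polynomial $\pi$ such that, for every $x\in U$, the map $\rho_x$ sends $P_x$ into $T_x$ and fixes $T_x$ pointwise, and $\pi_x$ satisfies~\eqref{eq:par} for all $u,v,w\in T_x$.
\end{lemma}
\begin{proof}
The value tables $(h_x(a))_{x\in U,\,a\in P_x}$ of unary polynomials form a subalgebra of $\prod_{(x,a)}P_x$. It is subdirect, as it contains the constants. The identity lies in the box whose factor at $(x,a)$ is $\{a\}$ if $a\in T_x$, and $P_x$ otherwise. Corollary~\ref{cor:box} gives $\rho$.

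Let $\Cc$ be the clone of those polynomials that preserve every $T_x$ and are idempotent on it. In this proof, $\Sg$ denotes closure under $\Cc$. Let $J=\{(x,a,b)\colon x\in U,\ a,b\in T_x\}$. Define $\alpha,\beta\in\prod_{(x,a,b)\in J}T_x$ to have entries $a$ and $b$, respectively, at $(x,a,b)$. Put
\[ E=\Sg(\alpha,\beta),\qquad \Sigma=\Sg\bigl(\{\alpha,\beta\}^3\setminus\{(\alpha,\alpha,\alpha)\}\bigr)\subseteq E^3. \]
If $(\alpha,\alpha,\alpha)\in\Sigma$, then the algebras $(T_x;\Cc)$ have a common $3$-cube term, and Theorem~\ref{thm:cube} gives $\pi$. So suppose for a contradiction that $\Sigma\neq E^3$. Then $\alpha\neq\beta$, and by idempotence $\Sigma$ contains every triple of $E^3$ that has a component equal to $\beta$.

Choose $\gamma=(\gamma_1,\gamma_2,\gamma_3)\in E^3\setminus\Sigma$ so that $\sum_i|E_i|$ is minimum, where $E_i=\Sg(\gamma_i,\beta)$. Let
\[ N_i=\{\delta\in E_i\colon\Sg(\delta,\beta)\neq E_i\},\qquad K=\Sigma\cap(E_1\times E_2\times E_3). \]
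Note that $\beta\in N_i$ and $\gamma_i\notin N_i$, and that $K$ is closed under $\Cc$.

\begin{claim}\label{cl:cross}
A triple $\delta\in E_1\times E_2\times E_3$ is in $K$ if and only if $\delta_i\in N_i$ for some $i$.
\end{claim}
\begin{proof}
If $\delta_i\in N_i$, then $\delta\in\Sigma$ by the choice of $\gamma$. Conversely, let $\delta\in\Sigma$ with $\delta_i\notin N_i$ for all $i$. We have $(\beta,\delta_2,\delta_3)\in\Sigma$ and $\gamma_1\in\Sg(\delta_1,\beta)$, so idempotence gives $(\gamma_1,\delta_2,\delta_3)\in\Sigma$. Repeating this in the other two components gives $\gamma\in\Sigma$, which is false.
\cqed\end{proof}

Let $\widehat K$ be the closure of $K$ under all polynomials. It contains the constants, so it is a subdirect product of $3|J|$ algebras of the form $P_x$. Call a box in $\prod_{(x,a,b)\in J}P_x$ {\em pinned} if its factor at each $(x,a,a)$ is $\{a\}$.

\begin{claim}\label{cl:pinned}
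If $\Lambda_1,\Lambda_2,\Lambda_3$ are pinned boxes and $\widehat K$ meets $\Lambda_1\times\Lambda_2\times\Lambda_3$, then $\Lambda_i\cap N_i\neq\emptyset$ for some $i$.
\end{claim}
\begin{proof}
By Corollary~\ref{cor:box}, the intersection contains a top tuple $\zeta=h(\kappa^1,\ldots,\kappa^r)$, where $h$ is a polynomial and $\kappa^1,\ldots,\kappa^r\in K$. Every element of $E$ has entry $a$ at $(x,a,a)$, and so does every component of $\zeta$. Thus $h_x(a,\ldots,a)=a$ for all $a\in T_x$, which gives $\rho\circ h\in\Cc$. Since $\zeta=\rho(\zeta)$, we get $\zeta\in K$. Now apply Claim~\ref{cl:cross}.
\cqed\end{proof}

For each $i$, start from the largest pinned box, which contains $N_i$. Shrink it to $\{\gamma_i\}$ by repeatedly replacing one factor with one of its steps. Along the way we find consecutive pinned boxes $\Lambda_i\supset\Lambda_i'\ni\gamma_i$ such that $\Lambda_i$ contains some $\delta_i\in N_i$, while $\Lambda_i'\cap N_i=\emptyset$. We show that $\widehat K$ meets $\Lambda_1'\times\Lambda_2'\times\Lambda_3'$, contradicting Claim~\ref{cl:pinned}.

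Let $w^i$ be $\gamma$ with $\gamma_i$ replaced by $\delta_i$, and let $w^{12}=(\delta_1,\delta_2,\gamma_3)$. These triples are in $K$ by Claim~\ref{cl:cross}. If all three steps from $\Lambda_i$ to $\Lambda_i'$ are absorbing, then $f(w^1,w^2,w^3)$ is the required element.

Otherwise, by symmetry, the first one is a quotient step, given by a homomorphism $h_1$ onto a basic algebra $Q_1$. We regard $h_1$ as defined on all elements of $\widehat K$ whose relevant entry lies in the factor being shrunk. These form a reachable subalgebra of $\widehat K$, which $h_1$ maps onto $Q_1$. Put
\[ Y=\widehat K\cap(\Lambda_1\times\Lambda_2\times\Lambda_3'),\qquad Y'=\widehat K\cap(\Lambda_1\times\Lambda_2'\times\Lambda_3'). \]
Then $w^1\in Y'$ and $w^2,w^{12}\in Y$. It suffices to show $h_1(Y')=Q_1$. The set $Y$ is reachable in $\widehat K$ and $h_1(w^1)\neq h_1(w^2)$, so $h_1(Y)=Q_1$ by Lemma~\ref{lem:meet}(a).

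If the second step is absorbing, then $Y'$ absorbs $Y$, and so $h_1(Y')=Q_1$. If it is a quotient step, given by $h_2$ onto $Q_2$, then $h_2(Y)=Q_2$ by the same argument as for $h_1$. The relation $(h_1,h_2)(Y)$ is not a bijection, because $w^1$ and $w^{12}$ agree under $h_1$ and differ under $h_2$. By Lemma~\ref{lem:center} it is $Q_1\times Q_2$, and again $h_1(Y')=Q_1$.
\end{proof}

\section{From strategies to solutions}\label{sec:strat}

\subsection{Strategies}

\paragraph*{Instances.}
A {\em skeleton} consists of a set $V$ of variables, a rooted tree $\Tt$, a partition $(V_t)_{t\in V(\Tt)}$ of $V$, and a family $\Ss$ of two-element subsets of $V$, called {\em scopes}. The {\em bag} $X_t$ is the union of $V_t$ and the part of the parent of $t$; for the root, $X_t=V_t$. We require every scope to lie in a bag. A {\em context} is a nonempty subset of a set $S\cup\{y,z\}$ that lies in a bag, where $S\in\Ss\cup\{\emptyset\}$ and $y,z\in V$.

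Fix a skeleton and a set $\Omega$ of size $d$. In this section an {\em instance} $I$ consists of nonempty domains $D_x\subseteq\Omega$ for $x\in V$, and constraints $(S,C)$ with $S\in\Ss$ and $C\subseteq\prod_{x\in S}D_x$. A scope need not carry a constraint.

A {\em polymorphism} of $I$ is a family $h=(h_x)_{x\in V}$ of operations of equal arity, one on each domain, that preserves every constraint. It need not be idempotent. Polymorphisms are closed under composition, they map solutions to solutions, and every solution is a constant polymorphism. A polymorphism has a property, such as being cyclic or being a permutation, if every $h_x$ has it. We call a $p$-ary polymorphism $c$ {\em lean} if $\prod_x(D_x;c_x)$ is lean. By Lemma~\ref{lem:lean}, an instance with an idempotent cyclic $p$-ary polymorphism has a lean one.

A {\em retraction} is a unary polymorphism $e$ with $e\circ e=e$. The $d!$-th power of any unary polymorphism is a retraction. The instance $e(I)$ has domains $e_x(D_x)$ and constraints $(S,e(C))$. Its solutions are the images under $e$ of the solutions of $I$, and they are solutions of $I$ too. If $h$ is a polymorphism of $I$, then $e\circ h$ restricts to a polymorphism of $e(I)$, which is idempotent and cyclic if $h$ is.

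\paragraph*{The relaxation.}
Let $F\supseteq\Omega$ be the free algebra over $\Omega$ in the variety generated by all Mal'tsev algebras with at most $d$ elements. It is finite and depends only on $d$. Every map from $\Omega$ to $F$, or to a Mal'tsev algebra with at most $d$ elements, extends to a homomorphism defined on $F$. For $C\subseteq\Omega^S$, let $\langle C\rangle$ be the subalgebra of $F^S$ generated by $C$.

\begin{definition}
A {\em strategy} for $I$ is a family $H$ of nonempty sets $H_W\subseteq\prod_{x\in W}D_x$, one for each context $W$, such that:
\begin{enumerate}[(S1)]
\item $\pr_WH_{W'}=H_W$ for all contexts $W\subseteq W'$;
\item $H_S\subseteq C$ for every constraint $(S,C)$;
\item every tuple of every $H_W$ is the restriction of a {\em formal solution} of $H$, that is, of some $\varphi\in F^V$ with $\pr_S\varphi\in\langle H_S\rangle$ for all $S\in\Ss$.
\end{enumerate}
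\end{definition}

We write $H_x$ for $H_{\{x\}}$. The restrictions of a single solution form a strategy, and a union of strategies is a strategy. So an instance that has a strategy has a greatest one, which contains the restrictions of all solutions.

\begin{lemma}\label{lem:strat}
Let $H$ be a strategy for $I$.
\begin{enumerate}[(a)]
\item For every polymorphism $h$, the sets $h(H_W,\ldots,H_W)$ form a strategy. Hence the greatest strategy is closed under polymorphisms, and $e(H)$ is a strategy for $e(I)$ whenever $e$ is a retraction.
\item If $I$ has a Mal'tsev polymorphism, then every tuple of every $H_W$ extends to a solution.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), only (S3) needs proof. We extend each map $\eta\colon\Omega^r\to\Omega$ to a map $\hat\eta\colon F^r\to F$, by induction on $r$. For $r=0$ let $\hat\eta=\eta$. For $r\geq1$, let $\hat\eta(\varphi_1,\ldots,\varphi_r)$ be the image of $\varphi_1$ under the endomorphism of $F$ that sends each $a\in\Omega$ to $\widehat{\eta(a,\cdot)}(\varphi_2,\ldots,\varphi_r)$.

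For any family $\eta=(\eta_x)_{x\in S}$ of $r$-ary maps and any $C\subseteq\Omega^S$, we claim that
\[ \hat\eta(\langle C\rangle,\ldots,\langle C\rangle)\subseteq\langle\eta(C,\ldots,C)\rangle. \]
This is trivial for $r=0$. Otherwise take $\varphi^1,\ldots,\varphi^r\in\langle C\rangle$, and write $\varphi^1=\tau(s^1,\ldots,s^\ell)$ for a term $\tau$ and tuples $s^j\in C$. Then $\hat\eta(\varphi^1,\ldots,\varphi^r)$ is $\tau$ applied to the tuples $\widehat{\eta(s^j,\cdot)}(\varphi^2,\ldots,\varphi^r)$. These lie in the right-hand side by induction, which proves the claim.

Extend each $h_x$ to $\Omega$ arbitrarily. By the claim, $\hat h$ maps formal solutions of $H$ to formal solutions of the new family. As $\hat h$ extends $h$, condition (S3) follows.

For (b), let $\mu$ be the Mal'tsev polymorphism, and choose homomorphisms $F\to(D_x;\mu_x)$ that fix $D_x$ pointwise. For every constraint $(S,C)$ they map $\langle H_S\rangle$ into $C$. So they turn a formal solution extending $s\in H_W$ into a solution extending $s$.
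\end{proof}

\subsection{Top tuples extend}

The following theorem is the correctness statement behind our algorithm.

\begin{theorem}\label{thm:ext}
Let $I$ be an instance with a lean polymorphism $c$, and let $H$ be its greatest strategy. Suppose that $s\in H_W$ and that $s_x$ is top in $(H_x;c_x)$ for all $x\in W$. Then $s$ extends to a solution of $I$.
\end{theorem}
\begin{proof}
Call an instance {\em reduced} if it has a greatest strategy $H$ and $H_x=D_x$ for all $x$. Restricting the domains to the sets $H_x$ keeps the greatest strategy, and $c$ stays lean. So it suffices to treat reduced instances. We use induction on the number $m$ of constraints, for all instances and all lean polymorphisms at once. The case $m=0$ is trivial, so let $m\geq1$.

The induction hypothesis is used only in the first claim, which deals with small contexts.

\begin{claim}\label{cl:pairs}
The theorem holds for reduced instances with $m$ constraints when $|W|\leq2$.
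\end{claim}
\begin{proof}
Suppose first that some constraint $(S,C)$ has its scope in a common bag with $W$. Then $W\cup S$ is a context. By Lemma~\ref{lem:strat}(a) and (S1), we have $H_{W\cup S}\sd\prod_{x\in W\cup S}D_x$. By Corollary~\ref{cor:box}, $s$ extends to a top tuple $s'\in H_{W\cup S}$. Remove the constraint $(S,C)$. The remaining instance is reduced, and its greatest strategy contains $H$. By induction it has a solution extending $s'$. This solution also satisfies $(S,C)$, by (S1) and (S2).

In particular $I$ has a solution, since $m\geq 1$. This settles the case $|W|=1$: either the variable occurs in a constraint, or its value in a solution can be changed freely.

Let $W=\{y,z\}$, and consider the graph whose edges are the scopes of the constraints. If $y$ and $z$ are in different components, we combine a solution extending $s_y$ with one extending $s_z$. Otherwise a path joins them. If $y$ and $z$ lie in the same part $V_t$, then any bag containing the first edge of this path contains $V_t$. If they lie in the parts of $t$ and of its parent, then the path has an edge between these two parts, and this edge lies in $X_t$. In both cases the first paragraph applies.
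\cqed\end{proof}

For the instance under consideration, let $R_U$ be the set of restrictions of solutions to $U$, and let $P_x=R_{\{x\}}$. Call $(I,U,s,\pi)$ an {\em obstruction} if:
\begin{enumerate}[(O1)]
\item $I$ is a reduced instance with $m$ constraints and an idempotent cyclic $p$-ary polymorphism;
\item $U$ is a context with $|U|\geq3$, and $s\in H_U\setminus R_U$, while every restriction of $s$ to a proper subset of $U$ extends to a solution;
\item $\pi$ is a polymorphism such that $\pi_x$ satisfies~\eqref{eq:par} on $P_x$ for every $x\in U$.
\end{enumerate}
This definition does not mention top elements, and this is what makes it stable under retractions. Indeed, if $e$ is a retraction with $e(s)=s$, then conditions (O1) and (O2) pass to $e(I)$ by Lemma~\ref{lem:strat}(a). Condition (O3) holds for $e\circ\pi$ as soon as $\pi_x$ satisfies~\eqref{eq:par} on $e_x(P_x)$ for all $x\in U$.

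\begin{claim}\label{cl:exists}
If the theorem fails for a reduced instance with $m$ constraints, then an obstruction exists.
\end{claim}
\begin{proof}
Take a top tuple $s\in H_U$ that does not extend, with $U$ inclusion-minimal. By Claim~\ref{cl:pairs} we have $|U|\geq3$, so (O1) and (O2) hold. The same claim gives $\Top(D_x)\subseteq P_x$, so $s_x\in\Top(P_x)$ by Lemma~\ref{lem:dense}.

Apply Lemma~\ref{lem:poly} to $R_U\sd\prod_{x\in U}P_x$. Replace each constant in $\rho$ and $\pi$ by a solution that extends it. This turns $\rho$ and $\pi$ into polymorphisms of $I$. The retraction $e=\rho^{d!}$ fixes $s$, and $e_x(P_x)=\Top(P_x)$ for $x\in U$. Hence $(e(I),U,s,e\circ\pi)$ is an obstruction.
\cqed\end{proof}

It remains to show that there is no obstruction. Suppose that there is one, and choose it with $\sum_x|D_x|$ minimum. Write $R=R_U$. Let $G_0$ be the set of tuples of $H_U$ all of whose proper restrictions extend to solutions. It is closed under polymorphisms, and $R\subsetneq G_0\subseteq\prod_{x\in U}P_x$. Choose an inclusion-minimal set $G$ that is closed under polymorphisms and satisfies $R\subsetneq G\subseteq G_0$. Any tuple of $G\setminus R$ can play the role of $s$, so we assume $s\in G\setminus R$.

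\begin{claim}\label{cl:perm}
A unary polymorphism $h$ is a permutation if and only if $h(s)\notin R$.
\end{claim}
\begin{proof}
If $h$ is a permutation, then its inverse is a power of $h$ and preserves $R$, so $h(s)\notin R$. Conversely, let $h(s)\notin R$. The images of $h(s)$ under unary polymorphisms form a subset of $G$ that is closed under polymorphisms and contains both $R$ and $h(s)$. By minimality this subset is $G$, so $h'(h(s))=s$ for some unary polymorphism $h'$. The retraction $e=(h'\circ h)^{d!}$ fixes $s$, so $(e(I),U,s,e\circ\pi)$ is an obstruction. By the choice of $I$, the map $e$ is the identity. Hence $h$ is a permutation.
\cqed\end{proof}

Fix distinct variables $i,j,\ell\in U$. Choose $a,b,b'\in R$ that differ from $s$ only at $i$, $j$ and $\ell$, respectively, and a solution $g_0$ extending $a$. The next claim says that near $s$, non-membership in $R$ behaves like a nonzero value of an additive function.

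\begin{claim}\label{cl:linear}
For a binary polymorphism $h$, it is impossible that exactly one of $h(s,s)$, $h(s,a)$ and $h(a,s)$ lies outside $R$.
\end{claim}
\begin{proof}
Fix a variable $x\in U$, and write tuples on $U$ as pairs: the entry at $x$, followed by the rest. A {\em rectangle at $x$} is a quadruple $(u,v),(u',v),(u,v'),(u',v')$ of tuples of $G$. If three corners of a rectangle are in $R$, then so is the fourth, say $(u,v)$. To see this, take $r^1,r^2,r^3\in R$ that agree with $(u,v)$ outside one variable each. For $r^1$ this variable is $x$, and for $r^2,r^3$ we take two further distinct variables of $U$. By~\eqref{eq:par},
\[ \pi\bigl((u',v),(u',v'),(u,v'),r^1,r^2,r^3\bigr)=(u,v). \]

The tuples $h(s,s),h(a,s),h(s,b),h(a,b)$ form a rectangle at $i$, and $h(a,b)\in R$. So it is impossible that exactly one of the first three lies outside $R$. The tuples $h(s,a),h(b',a),h(s,b),h(b',b)$ form a rectangle at $\ell$, whose second and fourth corners are in $R$. So $h(s,a)\in R$ if and only if $h(s,b)\in R$. The claim follows.
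\cqed\end{proof}

Induction on the arity extends this to any polymorphism $h$:
\begin{equation}\label{eq:position}
\text{if } h(s,\ldots,s)\notin R,\text{ then } h(a,\ldots,a,s,a,\ldots,a)\notin R\text{ for some position of }s.
\end{equation}
Indeed, Claim~\ref{cl:linear} applied to $h(u,v,\ldots,v)$ gives $h(s,a,\ldots,a)\notin R$ or $h(a,s,\ldots,s)\notin R$. In the second case we continue with the polymorphism $h(g_0,\cdot,\ldots,\cdot)$.

\begin{claim}\label{cl:q}
There is a binary polymorphism $q$ such that $q(\cdot,g_0)$ and $q(g_0,\cdot)$ are permutations, and $q(u,u)=a$ for all $u\in\prod_{x\in U}P_x$.
\end{claim}
\begin{proof}
Let $q(u,v)=\pi(u,v,g_0,g_0,g_0,g_0)$. The last property follows from~\eqref{eq:par}. Let $w^r$ be the value of $\pi$ with $s$ in position $r$ and $a$ elsewhere. Since $\pi(s,\ldots,s)=s$, some $w^r$ lies outside $R$, by~\eqref{eq:position}. The identities~\eqref{eq:par} give $w^4=w^5=w^6=a$ and
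\[ \pi(s,s,a,a,a,a)=\pi(a,s,s,a,a,a)=a. \]
By Claim~\ref{cl:linear}, either all or none of $w^1,w^2,w^3$ lie in $R$. Hence none does. Now apply Claim~\ref{cl:perm} to $w^1=q(s,a)$ and $w^2=q(a,s)$.
\cqed\end{proof}

So far we have only used parameters close to $s$. The next claim allows an arbitrary solution as a parameter. It is the step that lets us reach variables far from $U$ in the tree.

\begin{claim}\label{cl:twin}
Let $h$ be a binary polymorphism such that $h(\cdot,g_0)$ is a permutation. Then $h(\cdot,g)$ is a permutation for every solution $g$.
\end{claim}
\begin{proof}
After composing $h$ with the inverse of $h(\cdot,g_0)$, we may assume $h(u,g_0)=u$. Let $\bar g=\pr_Ug$, and suppose for a contradiction that $h(s,\bar g)\in R$. Define
\[ h'(u,v)=q\bigl(h(g_0,v),h(u,v)\bigr), \]
and let $h''(\cdot,v)$ be the $d!$-th power of the map $h'(\cdot,v)$. Both $h'$ and $h''$ are binary polymorphisms. The following three properties hold for $h'$, and therefore for $h''$:
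\begin{enumerate}[(i)]
\item $h''(\cdot,g_0)$ is a permutation, because $h'(\cdot,g_0)=q(g_0,\cdot)$;
\item $h''(a,v)=a$ for all $v\in\prod_{x\in U}P_x$, by Claim~\ref{cl:q};
\item $h''(s,\bar g)\in R$, because $h(a,\bar g)$ and $h(s,\bar g)$ are in $R$.
\end{enumerate}
By (i) and (ii), $h''(s,a)\notin R$ and $h''(a,s)\in R$. Claims~\ref{cl:linear} and~\ref{cl:perm} show that $u\mapsto h''(u,u)$ is a permutation.

Let $e=h''(\cdot,g)$. This is a retraction with $e(a)=a$ and $e(s)\in R$. The polymorphism $(u,v)\mapsto q(e(u),v)$ sends $(s,a)$ into $R$, and sends $(a,s)$ to $q(a,s)\notin R$. By the same two claims, $u\mapsto q(e(u),u)$ is a permutation. It sends every fixed point of $e$ in $R$ to $a$. Both $a$ and $e(\bar g)$ are such fixed points, so $e(\bar g)=a$.

Thus $h''(\bar g,\bar g)=a=h''(a,a)$, which gives $\bar g=a$. But then $h(s,\bar g)=s\notin R$, a contradiction.
\cqed\end{proof}

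\begin{claim}\label{cl:full}
We have $P_z=D_z$ for every $z\in V$.
\end{claim}
\begin{proof}
Choose a lean polymorphism of $I$, and let $f$ be its ternary term. By Claim~\ref{cl:pairs}, $\Top(D_z)\subseteq P_z$. So it suffices to show that no reachable subalgebra $B$ of $D_z$ has an absorbing step $B'$.

Suppose otherwise. Then $B'$ contains a top element of $D_z$, so some solution $g$ has $g_z\in B'$. Since $f(s,s,s)=s$, by~\eqref{eq:position} and Claim~\ref{cl:perm} one of $f(\cdot,g_0,g_0)$, $f(g_0,\cdot,g_0)$ and $f(g_0,g_0,\cdot)$ is a permutation. By Claim~\ref{cl:twin} it remains a permutation when $g_0$ is replaced with $g$. However, it then maps $B$ into the smaller set $B'$.
\cqed\end{proof}

By Claims~\ref{cl:q} and~\ref{cl:twin}, both $q(\cdot,g)$ and $q(g,\cdot)$ are permutations for every solution $g$. By Claim~\ref{cl:full}, every value of every variable occurs in a solution. Hence each $q_z$ is a quasigroup operation on $D_z$. Its divisions, defined by $q(u/v,v)=u$ and $q(v,v\backslash u)=u$, are obtained by iterating $q$ in one argument $d!-1$ times. So they are polymorphisms, and
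\[ \mu(u,v,w)=q\bigl(u/(v\backslash v),\ v\backslash w\bigr) \]
is a Mal'tsev polymorphism of $I$. By Lemma~\ref{lem:strat}(b), the tuple $s$ extends to a solution. This contradicts (O2) and completes the proof.
\end{proof}

\section{The algorithm}\label{sec:algo}

We now prove Theorem~\ref{thm:main}. Fix a Taylor language $\Gamma$. By Section~\ref{sec:prelims}, we may assume that it has a polymorphism $c$ for which $(D;c)$ is lean. Let $d$ be the largest size of $D$ or of a relation of $\Gamma$. The algebra $F$ and the top elements of all subalgebras of $D$ and of the relations of $\Gamma$ are computed in advance.

\subsection{Splitting along the decomposition}

\begin{lemma}\label{lem:split}
In time $\Oh(k^2\cdot n)$, the input can be transformed into an equivalent instance $I$ on a skeleton with $\Oh(n)$ variables and scopes. The tree has $\Oh(n/k)$ nodes, each with at most two children, and the bags have size $\Oh(k)$. The operation $c$ induces a lean polymorphism of $I$, and a solution of $I$ gives a solution of the input in linear time.
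\end{lemma}
\begin{proof}
Turn each constraint into a new variable, whose domain is the set of tuples of its relation. For each position of the constraint, add a binary constraint saying that the corresponding entry equals the variable in that position. We obtain $\Oh(n)$ binary constraints, whose graph is the incidence graph. All domains are subalgebras of powers of $(D;c)$, so $c$ is lean. We identify each domain with a subset of $\Omega$.

Make the decomposition nice, so that it has $\Oh(n)$ nodes, each node has at most two children, and each node is the topmost node of at most one vertex; see~\cite[Section~4.3]{FLPSW}. Going bottom-up, cut off a subtree whenever it has at least $k$ remaining nodes. This partitions the tree into $\Oh(n/k)$ connected pieces with at most $2k$ nodes each. Contract each piece and unite its bags. A vertex of the union either has its topmost node in the piece or lies in the top bag of the piece, so the union has size at most $3k+1$. Duplicate nodes to make the tree binary again; this at most doubles their number.

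Finally, let $V_t$ consist of a fresh copy of each vertex in the bag of $t$. Join copies of the same vertex at adjacent nodes by equality constraints. Place each binary constraint on the copies at one node that contains both of its vertices. Let $\Ss$ be the set of scopes used.
\end{proof}

The bags $X_t$ of the skeleton form a tree decomposition, and each variable lies in at most three of them. So there are $\Oh(n)$ pairs $(S,t)$ with $S\in\Ss\cup\{\emptyset\}$ and $S\subseteq X_t$, and there are $\Oh(k^2\cdot n)$ contexts. We list the contexts and link each to its subsets by radix sort.

\subsection{Computing the greatest strategy}

We maintain a set $H_W$ for each context, and a representation of a subalgebra $M_t$ of $F^{X_t}$ for each node. Initially $M_t=F^{X_t}$, and $H_W$ consists of all tuples in $\prod_{x\in W}D_x$ that satisfy the constraints with scope $W$. We then apply the following rules until none of them changes anything. If a set becomes empty, we reject.

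\begin{enumerate}[{\bf Rule 1.}]
\item For contexts $W\subseteq W'$, delete from $H_W$ the tuples with no extension in $H_{W'}$, and delete from $H_{W'}$ the tuples whose restriction is not in $H_W$.
\item For a scope $S\subseteq X_t$, keep in $M_t$ only the tuples whose restriction to $S$ is in $\langle H_S\rangle$.
\item For adjacent nodes $t,t'$, keep in $M_t$ only the tuples that agree on $X_t\cap X_{t'}$ with a tuple of $M_{t'}$.
\item For $S\in\Ss\cup\{\emptyset\}$ with $S\subseteq X_t$, and for all $y,z\in X_t$, intersect $H_W$ with $\pr_WM_t$, where $W=S\cup\{y,z\}$.
\end{enumerate}

\begin{lemma}\label{lem:correct}
The procedure rejects if $I$ has no strategy. Otherwise it computes the greatest strategy.
\end{lemma}
\begin{proof}
Let $H^*$ be any strategy. Each rule preserves the following invariant: $H^*_W\subseteq H_W$ for all $W$, and every formal solution of $H^*$ restricts to a tuple of every $M_t$. So if a strategy exists, the procedure does not reject, and its output contains all strategies.

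Conversely, suppose that the procedure stops without rejecting. Then (S1) and (S2) hold. By Rule~3, adjacent relations $M_t$ have the same projection to their common variables. The bags form a tree decomposition, so any tuple of any $M_t$ can be extended node by node to some $\varphi\in F^V$ that restricts into all of these relations. By Rule~2, $\varphi$ is a formal solution of $H$. Rules~4 and~1 now give (S3).
\end{proof}

The next lemma implements Rule~4 for all pairs $y,z$ at once.

\begin{lemma}\label{lem:pairs}
Given a representation of a subalgebra $M$ of $F^\ell$, all projections of $M$ to at most two coordinates can be computed in time $\Oh(\ell^2)$.
\end{lemma}
\begin{proof}
Let $w^1,\ldots,w^r$ be the $\Oh(\ell)$ tuples of the representation. They generate $M$, so each $\pr_yM$ can be found in time $\Oh(\ell)$. Fix a list of the Mal'tsev algebras with at most $|F|$ elements, up to isomorphism. For each coordinate $y$ and each homomorphism $h$ from $\pr_yM$ onto an algebra $Q$ of the list, form the string $(Q,h(w^1_y),\ldots,h(w^r_y))$. There are $\Oh(\ell)$ strings, so radix sort groups the equal ones in time $\Oh(\ell^2)$.

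The strings of $(y,h)$ and $(z,h')$ are equal exactly when the target algebras coincide and $h(\varphi_y)=h'(\varphi_z)$ for all $\varphi\in M$. By Theorem~\ref{thm:rep}(c), a pair $(a,b)\in\pr_yM\times\pr_zM$ is in $\pr_{y,z}M$ if and only if $h(a)=h'(b)$ for all such $h,h'$. This takes constant time to check for each $y,z$.
\end{proof}

\begin{lemma}\label{lem:time}
The procedure can be implemented in time $\Oh(k^3\cdot n)$. The same total bound holds if we repeatedly delete values from the sets $H_x$ and resume it.
\end{lemma}
\begin{proof}
We apply every instance of a rule once, and queue it again only when a set that it depends on shrinks. These sets are $H_W$ and $H_{W'}$ for Rule~1, $H_S$ for Rule~2, $M_{t'}$ for Rule~3, and $M_t$ for Rule~4. Each $H_W$ has constant size, so it shrinks $\Oh(1)$ times. By Theorem~\ref{thm:rep}(a), each $M_t$ shrinks $\Oh(k)$ times, and we can detect this from the size of its signature. Both bounds remain valid under additional deletions.

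Rule~1 has $\Oh(k^2\cdot n)$ instances, each applied $\Oh(1)$ times at constant cost. Rule~2 has $\Oh(n)$ instances, each applied $\Oh(1)$ times at cost $\Oh(k^2)$, by Theorem~\ref{thm:rep}(b).

For Rule~3, we form a representation of $M_t\times M_{t'}$ with the coordinates of $M_t$ first. This is done by padding the tuples of each representation with one fixed tuple of the other relation. We then impose $\Oh(k)$ equalities using Theorem~\ref{thm:rep}(b), and truncate all tuples to the first $|X_t|$ coordinates. The cost is $\Oh(k^3)$. There are $\Oh(n/k)$ instances, each applied $\Oh(k)$ times, for a total of $\Oh(k^3\cdot n)$.

For Rule~4, we go through the constantly many tuples $s\in\Omega^S$. For each, we use Theorem~\ref{thm:rep}(b) to keep only the tuples of $M_t$ that extend $s$, and apply Lemma~\ref{lem:pairs} to the result. This costs $\Oh(k^2)$. There are $\Oh(n)$ instances, each applied $\Oh(k)$ times, again for a total of $\Oh(k^3\cdot n)$.
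\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:split} and run the procedure. If it rejects, then there is no strategy, and hence no solution.

Otherwise we have the greatest strategy $H$. Pick a variable $x$ and a value $a\in\Top(H_x)$. By Theorem~\ref{thm:ext}, some solution assigns $a$ to $x$. Replace $D_x$ and $H_x$ by $\{a\}$, and resume the procedure. The operation $c$ is still a lean polymorphism. The new instance has a solution, and each of its strategies is a strategy for the old instance. So the invariant in the proof of Lemma~\ref{lem:correct} still holds, and we obtain the greatest strategy of the new instance.

We repeat this for all variables. At the end every $H_x$ is a singleton, and by (S1) and (S2) these values form a solution. The total time is $\Oh(k^3\cdot n)$ by Lemma~\ref{lem:time}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:dich} and~\ref{cor:nodec}]
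If $\mathrm{P}\neq\mathrm{NP}$ and $\CSP(\Gamma)$ is in P, then $\Gamma$ is Taylor and Theorem~\ref{thm:main} applies. For the converse, use the decomposition with a single bag.

For Corollary~\ref{cor:nodec}(a), the algorithm of~\cite[Theorem~1.1]{FLPSW}, run with doubling estimates of $k$, finds a decomposition of width $\Oh(k^2)$ in time $\Oh(k^7\cdot n\log n)$. For (b), recursive use of the planar separator theorem~\cite{LT} gives width $\Oh(\sqrt n)$. For (c), take a star whose central bag contains all variables, with one leaf for each constraint.
\end{proof}

\section{Conclusions}\label{sec:concl}

For constraint satisfaction over a fixed language, we have shown that polynomial time and fully polynomial FPT time coincide, unless $\mathrm{P}=\mathrm{NP}$. The algorithm never determines which values extend to solutions; it is enough that the top values do. We close with some questions.

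For linear equations the exponent $3$ can be lowered to $\omega-1$~\cite{Sol}. In our algorithm, both Rule~3 and Rule~4 account for the cubic factor.

\medskip\noindent{\bf Q1.}\quad Can every Taylor language be solved in time $\Oh(k^2\cdot n)$, or even $\Oh(k^{\omega-1}\cdot n)$?\medskip

The constant in Theorem~\ref{thm:main} is governed by the size of the free algebra $F$. The much better constant in~\cite{Bod26} suggests that a smaller relaxation may suffice.

\medskip\noindent{\bf Q2.}\quad Is there an algorithm with running time $d^{\Oh(d)}\cdot k^{\Oh(1)}\cdot n$, where $d$ is the domain size?\medskip

For valued constraints, the known general algorithm first determines which tuples extend to feasible solutions. The Horn example from Section~\ref{sec:intro} shows that under SETH this step cannot be done within our time bounds.

\medskip\noindent{\bf Q3.}\quad Can every tractable valued CSP be solved in time $k^{\Oh(1)}\cdot n^{1+o(1)}$?

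\end{document}
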